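\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf\Large A characterization}

\centerline{\bf\Large of the Arthur packets}

\centerline{\bf\Large of real reductive groups}

\bigskip
Let $G$ be a connected quasi-split reductive group over $\R$, with dual group $\hat G$ and
$L$-group ${}^LG$. By a character we mean a complex linear combination of characters of
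irreducible admissible representations of $G(\R)$. The representations which occur are its
constituents. An Arthur parameter $\psi:W_\R\times SL(2,\C)\to{}^LG$ is algebraic on $SL(2,\C)$
and restricts to a bounded Langlands parameter on $W_\R$. With
$h_\psi=d\psi(\mathrm{diag}(1,-1))$ it defines the Langlands parameter
$\phi_\psi(w)=\psi(w,1)\,\|w\|^{h_\psi/2}$.

Arthur \cite{A} conjectured that to $\psi$ there belongs a stable character $\eta_\psi$, whose
constituents form the packet of $\psi$. The properties he asked for do not characterize
$\eta_\psi$; see also the introduction of \cite{C}. Adams, Barbasch and Vogan \cite{ABV}
constructed such characters from the characteristic cycles of sheaves on a space of Langlands
parameters, and $\eta_\psi$ will always denote their character. There remained the problem of
recognizing the $\eta_\psi$ among all stable characters by means of the representation theory of
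$G(\R)$. We solve it by attaching two numbers to a character $\eta\neq0$ with infinitesimal
character $\lambda$.

Let $\hat T\subseteq\hat G$ be a maximal torus, $W$ its Weyl group and $X=X_*(\hat T)$ the
lattice of weights of $G$, so that $\lambda\in X\otimes\C$. Fix a scalar product on
$X\otimes\R$ which is invariant under $W$ and the Galois group. An irreducible representation
$\pi$ is the Langlands quotient of a representation induced from $\tau\otimes e^{\nu(\pi)}$,
with $\tau$ tempered and $\nu(\pi)$ real and dominant. The first number measures the growth of
matrix coefficients:
$$ e(\eta)=\max\{\,|\nu(\pi)|\ :\ \pi\hbox{ a constituent of }\eta\,\}\ . $$

The second comes from coherent continuation. Let $H$ be the connected centralizer of
$\exp(2\pi i\lambda)$ in $\hat G$, with Lie algebra $\fh$. Its roots are the $\alpha$ with
$\alpha(\lambda)\in\Z$, and its Weyl group $W(\lambda)$ contains the stabilizer $W_\lambda$ of
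$\lambda$. A coherent family assigns to each $\lambda_1\in\lambda+X$ a character
$\Theta(\lambda_1)$ with infinitesimal character $\lambda_1$, such that
$\Theta(\lambda_1)\otimes V=\sum_\kappa\Theta(\lambda_1+\kappa)$ for every algebraic
representation $V$ of $G$. Here $\kappa$ runs over the weights of $V$ with multiplicity. The
group $W(\lambda)$ acts by $(w\Theta)(\lambda_1)=\Theta(w^{-1}\lambda_1)$. There is a unique
$W_\lambda$-invariant family $\Theta_\eta$ with $\Theta_\eta(\lambda)=\eta$ (\cite{V1}, 7.2 and
7.3). The irreducible constituents $\sigma$ of $\C[W(\lambda)]\,\Theta_\eta$ will be called the
{\it types} of $\eta$.

The Springer correspondence attaches to $\sigma$ a nilpotent orbit $\Oo_\sigma\subseteq\fh$. We
normalize it so that the trivial representation goes to $\{0\}$ and the sign representation to
the regular orbit. For a nilpotent orbit $\Oo$ put $r(\Oo)=|h|/2$, where $(\xi,h,f)$ is an
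$\mathfrak{sl}_2$-triple with $\xi\in\Oo$. Then
$$ r(\eta)=\min\{\,r(\Oo_\sigma)\ :\ \sigma\hbox{ a type of }\eta\,\}\ . $$
By transport of structure this does not depend on the choice of $\lambda$ in its $W$-orbit.

{\bf Theorem 1}. {\it Let $\eta\neq0$ be a stable character of $G(\R)$ with infinitesimal
character $\lambda$. Then
$$ r(\eta)\ \leq\ e(\eta)\ . $$
Equality holds if and only if $\eta$ is a linear combination of characters $\eta_\psi$ for which
the elements $h_\psi$ all have the same length. This length is then $2e(\eta)$.}

No integrality or regularity is assumed for $\lambda$. Call a stable character {\it extremal} if
equality holds. By theorem 1 an irreducible representation belongs to an Arthur packet exactly
when it is a constituent of an extremal character. In view of \cite{AIMV}, the constituents of an
extremal character are therefore unitary. The individual packets are obtained as follows.

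{\bf Theorem 2}. {\it Let $\phi$ be a Langlands parameter with infinitesimal character
$\lambda$ and $L$-packet $\Pi_\phi$. Let $c$ be the common length of the exponents $\nu(\pi)$
for $\pi\in\Pi_\phi$. Consider stable characters $\eta$ with infinitesimal character $\lambda$
such that
\begin{enumerate}
\item[(a)] all constituents $\pi'$ of $\eta-\sum_{\pi\in\Pi_\phi}\pi$ satisfy $|\nu(\pi')|<c$,
\item[(b)] all types $\sigma$ of $\eta$ satisfy $r(\Oo_\sigma)\geq c$.
\end{enumerate}
Such an $\eta$ exists if and only if $\phi=\phi_\psi$ for an Arthur parameter $\psi$. It is then
unique and equal to $\eta_\psi$. Among the orbits $\Oo_\sigma$ of its types there is a smallest
one for the closure order, and this is the orbit defined by the restriction of $\psi$ to
$SL(2,\C)$.}

Descriptions without characteristic cycles were known for special parameters and for special
groups. See \cite{AJ} for regular integral $\lambda$, and \cite{BV} for unipotent parameters of
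complex groups. For real groups the union of the unipotent packets of a given orbit is described
by annihilators in \cite{ABV}, chapter 27. For classical groups Arthur \cite{A2} defines
stable characters by twisted transfer to $GL(N)$, and these are compared with the $\eta_\psi$ in
\cite{AAM}. In \cite{AIMV} every $\eta_\psi$ is obtained by induction from a unipotent parameter
of a Levi subgroup.

Closest to theorem 2 are recent results for $p$-adic groups. There $\eta_\psi$ is singled out by
one bound on the parameters of its constituents and a second bound on those of their Aubert
duals. This is proved by Ciubotaru and Okada \cite{CO} in the unipotent case. In \cite{C} it is
proved for classical groups, under a hypothesis on Aubert duality, and it is conjectured in
general (loc.\ cit.\ conjecture 14.1). The idea of using two opposite bounds is taken from these
papers. Real groups have no Aubert involution, and condition (b) is our substitute for it.
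Closest in method is the work of Barbasch and Trapa \cite{BT}, who combine coherent continuation,
characteristic cycles and Springer representations to study stable sums of special unipotent
representations. See also \cite{BAM}.

\underbar{Proof of theorem 1}: We use two results from the literature, stated as theorems 3 and 4
at the places where they are needed. Theorem 3 is contained in \cite{ABV} and rests on
\cite{V2}. Theorem 4 is due to Rossmann and Tanisaki. From them we compute $e(\eta)$ and
$r(\eta)$ in one and the same basis of the stable characters. The two expressions are then
compared by a lemma on $\mathfrak{sl}_2$-triples, whose proof we give last.

{\it Notations}. The scalar product extends to a nondegenerate ${}^LG$-invariant bilinear form
$(\ ,\ )$ on the Lie algebra of $\hat G$, by which we identify $\fh$ with its dual. Real parts in
$X\otimes\C$ are taken with respect to $X\otimes\R$. An element of $\fh$ is called real if it is
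$H$-conjugate to an element of $X\otimes\R$. Fix positive roots for which $\re\lambda$ is
dominant. Let $\fn\subseteq\fh$ be the sum of the root spaces with $\alpha(\lambda)>0$, and let
$P\subseteq H$ be the parabolic subgroup whose Lie algebra $\fp$ has nilradical $\fn$. Write
$W_\R=\C^*\cup j\C^*$, with $\|z\|=z\bar z$ and $\|j\|=1$.

{\it Parameters}. We recall \cite{ABV}, chapters 5 and 6. Let $J$ be the variety of all
$y\in{}^LG\setminus\hat G$ with $y^2=\exp(2\pi i\lambda)$. For $y\in J$ conjugation by $y$ is an
involution $\theta$ of $H$. Let $K$ be its group of fixed points, and let $\fk$ and $\fs$ be its
eigenspaces in $\fh$ for $1$ and $-1$. The group $H$ has finitely many orbits on $J$, each of
them open and closed. It also has finitely many orbits on
$$ Y(\lambda)=J\times H/P\ . $$
Every orbit $S$ contains a point $(y,P)$ for which $\theta$ preserves $\hat T$. Put
$\mu=\theta\lambda$ and
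$$ \phi_S(z)=z^\lambda\bar z^{\mu}\ ,\qquad \phi_S(j)=\exp(-\pi i\lambda)\,y\ ,\qquad
   \nu_S=\tfrac12\re(\lambda+\mu)\ . $$
Then $S\mapsto\phi_S$ is a bijection from the orbits to the classes of Langlands parameters with
infinitesimal character $\lambda$. The exponent of each member of $\Pi_{\phi_S}$ is
$W$-conjugate to $\nu_S$. The geometric parameter space of \cite{ABV} is
$\hat G\times_HY(\lambda)$. It has the same orbits, closure relations and microlocal
multiplicities as $Y(\lambda)$.

{\it Standard characters}. Let $I_S$ be the sum of the standard representations whose Langlands
quotients are the members of $\Pi_{\phi_S}$. The packets $\Pi_{\phi_S}$ are disjoint, and they
are nonempty because $G$ is quasi-split. Any other constituent of a standard representation has
a dominant exponent strictly below that of the Langlands quotient (\cite{BW}, IV.4.13), and
hence a strictly shorter one. So
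\begin{equation}
I_S=\sum_{\pi\in\Pi_{\phi_S}}\pi\ +\ \bigl(\hbox{terms $\pi'$ with }|\nu(\pi')|<|\nu_S|\bigr)\ .
\end{equation}

Let $F(\lambda)$ be the space of $H$-invariant complex functions on $Y(\lambda)$. Put
$\lambda'=\lambda+2\rho$, where $2\rho\in X$ is the sum of the positive roots of $G$. Then
$\lambda'$ is regular and has the same $H$ and $J$ as $\lambda$. Its parabolic subgroup is a
Borel subgroup $B\subseteq P$, so there is a projection $p:Y(\lambda')\to Y(\lambda)$. For a
simple root $\alpha$ of $H$ let $p_\alpha:Y(\lambda')\to J\times H/P_\alpha$ be the associated
$\mathbb{P}^1$-bundle, and let $p_{\alpha*}$ be integration along its fibres with respect to the
Euler characteristic. Evaluation at $\lambda'$ identifies the coherent families with the
characters of infinitesimal character $\lambda'$. Thus $W(\lambda)$ acts on the latter.

{\bf Theorem 3}. {\it
\begin{enumerate}
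\item The $I_S$ are a basis of the stable characters with infinitesimal character $\lambda$.
Hence $\langle I_S,f\rangle=f(S)$ identifies this space with the dual of $F(\lambda)$.
\item The translation $\Theta(\lambda')\mapsto\Theta(\lambda)$ preserves stability. On stable
characters it is the transpose of $p^*:F(\lambda)\to F(\lambda')$.
\item The action of $W(\lambda)$ preserves the stable characters with infinitesimal character
$\lambda'$. The contragredient action on $F(\lambda')$ is given on simple reflections by
$s_\alpha f=p_\alpha^*p_{\alpha*}f-f$.
\end{enumerate}}

For the first assertion see \cite{S} and \cite{ABV}, chapter 18. Under the pairing of
\cite{ABV}, theorem 1.24, between representations and equivariant sheaves, $I_S$ corresponds to
the Euler characteristic of the stalk at $S$. The second and third assertions are the
adjointness formulas for translation functors and for Hecke operators under this pairing
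(\cite{ABV}, chapters 16 and 17, with the Hecke parameter put equal to $1$).

To see the sign convention, take $G=SL(2)$. Let $D$ be the sum of a discrete series packet and
$V$ the finite dimensional representation with the same infinitesimal character. The group $K$
has the orbits $\C^*$ and $\{0,\infty\}$ on $\mathbb{P}^1$, with standard characters $D$ and
$D+V$. The third assertion gives $sD=D+2V$ and $sV=-V$.

{\it The microlocal basis}. Let $\Eu_S\in F(\lambda)$ be the local Euler obstruction of the
closure $\overline S$. It is supported on $\overline S$ and equals $1$ on $S$. Its characteristic
cycle is, up to sign, the closure of the conormal bundle of $S$. The $\Eu_S$ are a basis of
$F(\lambda)$. Let $\eta_S$ be the dual basis of stable characters. These are the microlocal
characters of \cite{ABV}, chapter 19, and by definition (loc.\ cit.\ chapter 22)
$$ \eta_\psi=\eta_S\qquad\hbox{if}\quad\phi_S=\phi_\psi\ . $$
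The coefficient of $I_{S'}$ in $\eta_S$ is the coefficient of $\Eu_S$ in the indicator function
of $S'$. Therefore
\begin{equation}
\eta_S=I_S+\bigl(\hbox{terms $I_{S'}$ with $S\subseteq\overline{S'}$ and $S'\neq S$}\bigr)\ .
\end{equation}
From now on write $\eta=\sum_Sa_S\eta_S$.

{\it The exponents}. We first show that $|\nu_S|$ decreases strictly along the closure order.

{\bf Lemma 1}. {\it If $S\subseteq\overline{S'}$ and $S'\neq S$, then $|\nu_{S'}|<|\nu_S|$.}

Both orbits lie over the same $H$-orbit of $J$. Choose $(y,P)\in S$ as above and regard $S$ and
$S'$ as $K$-orbits on $H/P$. The map
$$ gP\ \longmapsto\ \bigl(gP,\ \theta(g)\,\theta P\bigr) $$
identifies $H/P$ with the fixed locus of the involution $(x,x')\mapsto(\theta x',\theta x)$ of
$H/P\times H/\theta P$. Let $\Omega$ be the $H$-orbit of a fixed point. The tangent space of
$\Omega$ at this point is a quotient of $\fh$, on which the involution acts through $\theta$. Its
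fixed part is the image of $\fk$. Hence every $K$-orbit in the fixed locus of $\Omega$ is open in
this locus, and so it is also closed there. It follows that $S$ and $S'$ lie in different
$H$-orbits $\Omega$ and $\Omega'$, with $\Omega\subseteq\overline{\Omega'}$.

Let $\mu^+$ be the $W(\lambda)$-conjugate of $\mu$ which is dominant for $H$. The $H$-orbits on
$H/P\times H/\theta P$ are indexed by the double cosets $W_\lambda wW_{\mu^+}$ in $W(\lambda)$.
Any $K$-orbit contains a point $gP$ such that $g\hat Tg^{-1}$ is $\theta$-stable. Then
$n=g^{-1}\theta(g)$ normalizes $\hat T$, and $(y,gP)$ is conjugate to $(ny,P)$. If
$n\mu=w\mu^+$, this $K$-orbit lies in the $H$-orbit indexed by $w$, and its exponent is
$\frac12\re(\lambda+w\mu^+)$.

Let $w$ and $w'$ be the shortest representatives of the double cosets of $\Omega$ and $\Omega'$.
It remains to show $(\re\lambda,w\re\mu^+)>(\re\lambda,w'\re\mu^+)$. We have $w<w'$ in the Bruhat
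order. So $w'$ is reached from $w$ by steps $v\mapsto s_\beta v$, in which $\beta$ and
$v^{-1}\beta$ are positive roots of $H$. Such a step lowers $(\re\lambda,v\re\mu^+)$ by a
positive multiple of $\beta(\lambda)\,\beta(v\mu^+)\geq0$. If this product vanishes, the step
does not change the double coset. So at least one step lowers the scalar product strictly, which
proves lemma 1.

By (1), (2) and lemma 1
\begin{equation}
\eta_S=\sum_{\pi\in\Pi_{\phi_S}}\pi\ +\ \bigl(\hbox{terms $\pi'$ with }|\nu(\pi')|<|\nu_S|\bigr)\ .
\end{equation}
Since the $L$-packets are disjoint and nonempty, the terms of greatest length in
$\sum a_S\eta_S$ cannot cancel. Hence
\begin{equation}
e(\eta)=\max\{\,|\nu_S|\ :\ a_S\neq0\,\}\ .
\end{equation}

{\it The types}. The conormal space of $S$ at $(y,P)$ is $(\fk+\fp)^\perp=\fs\cap\fn$. The set
$\Ad(H)(\fs\cap\fn)$ is irreducible and consists of nilpotent elements. Let $\Oo_S$ be its dense
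$H$-orbit. Below, $Z$ always denotes a closed union of nilpotent orbits of $\fh$, and
$F_Z(\lambda)$ denotes the span of the $\Eu_S$ with $\Oo_S\subseteq Z$.

{\bf Lemma 2}. {\it The character $\eta$ has a type $\sigma$ with $\Oo_\sigma\subseteq Z$ if and
only if $a_S\neq0$ for some $S$ with $\Oo_S\subseteq Z$.}

The second condition says that $\eta$ does not vanish on $F_Z(\lambda)$. To prove the lemma we
describe this space in terms of $W(\lambda)$, first for the regular element $\lambda'$.

{\bf Theorem 4}. {\it The space $F_Z(\lambda')$ is stable under $W(\lambda)$. If the orbit $\Oo$
is open in $Z$, then every irreducible constituent $\sigma$ of
$F_Z(\lambda')/F_{Z\setminus\Oo}(\lambda')$ satisfies $\Oo_\sigma=\Oo$.}

Here $F(\lambda')$ is the direct sum, over the $H$-orbits in $J$, of the spaces of $K$-invariant
functions on $H/B$. Each of these is a submodule of the space of functions invariant under the
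identity component of $K$, so we may take $K$ connected. Rossmann \cite{R} lets $W(\lambda)$ act
on the span of the conormal bundles of the $K$-orbits. He shows that the filtration by images
under the moment map is stable, and that its graded pieces are sums of Springer representations
of the corresponding orbits. This is recalled in \cite{CNT}, section 2. By Tanisaki \cite{T},
theorem 1, the characteristic cycle map is equivariant for this action. The conventions of these
papers agree with ours up to a twist by the sign character. Ours is fixed by the constant
function, which is $W(\lambda)$-invariant and belongs to the orbit $\{0\}$.

Enlarge the empty set to $Z$, and then $Z$ to the nilpotent cone, by one orbit at a time.
Theorem 4 shows that all constituents $\sigma$ of $F_Z(\lambda')$ satisfy
$\Oo_\sigma\subseteq Z$, and that no constituent of $F(\lambda')/F_Z(\lambda')$ does. If
$F(\lambda')[\sigma]$ denotes the isotypic component, we get
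\begin{equation}
F_Z(\lambda')=\bigoplus_{\Oo_\sigma\subseteq Z}F(\lambda')[\sigma]\ .
\end{equation}

{\it Passage to singular $\lambda$}. By theorem 3, $s_\alpha f=f$ means
$p_\alpha^*p_{\alpha*}f=2f$. This holds exactly when $f$ is constant on the fibres of
$p_\alpha$. The group $W_\lambda$ is generated by the simple reflections $s_\alpha$ with
$\alpha(\lambda)=0$. Any two points in a fibre of $p$ are joined by a chain of fibres of the
corresponding $p_\alpha$. So $p^*$ identifies $F(\lambda)$ with $F(\lambda')^{W_\lambda}$.

Since $p$ is smooth with connected fibres, $p^*\Eu_S=\Eu_{S'}$ for the dense orbit $S'$ in
$p^{-1}(S)$. The conormal spaces of $S'$ are those of $S$, so that $\Oo_{S'}=\Oo_S$. Hence
$F_Z(\lambda)=F(\lambda)\cap F_Z(\lambda')$, and (5) gives
\begin{equation}
F_Z(\lambda)=\bigoplus_{\Oo_\sigma\subseteq Z}F(\lambda')[\sigma]^{W_\lambda}\ .
\end{equation}
Let $\eta'$ be the linear form on $F(\lambda')$ which first averages over $W_\lambda$ and then
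applies $\eta$. It is $W_\lambda$-invariant and restricts to $\eta$ on $F(\lambda)$. By theorem 3
and the uniqueness of $\Theta_\eta$ we have $\eta'=\Theta_\eta(\lambda')$. The representations of
$W(\lambda)$ are self-dual. So $\sigma$ is a type of $\eta$ if and only if $\eta'$ is nonzero on
$F(\lambda')[\sigma]$, that is, if and only if $\eta$ is nonzero on
$F(\lambda')[\sigma]^{W_\lambda}$. Together with (6) this proves lemma 2.

{\it Comparison of the two lengths}. The next lemma is a form of the known optimality of the
Jacobson--Morozov cocharacter in the sense of Kempf \cite{K}. We need it for real elements and
with its case of equality, so we include a proof further below.

{\bf Lemma 3}. {\it Let $\nu\in\fh$ be real, and let $\xi\in\fh$ be a sum of eigenvectors of
$\ad\nu$ with eigenvalues $\geq1$. Let $(\xi,h,f)$ be an $\mathfrak{sl}_2$-triple, which is zero
if $\xi=0$. Then $|h|\leq2|\nu|$. If equality holds, then $h$ is $H$-conjugate to $2\nu$, and the
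component $\xi_1$ of $\xi$ for the eigenvalue $1$ belongs to an $\mathfrak{sl}_2$-triple
$(\xi_1,2\nu,f_1)$.}

Let $\Oo$ be a nilpotent orbit with neutral element $h$. Every orbit in its closure meets the sum
of the eigenspaces of $\ad h$ with eigenvalues $\geq2$. A nilpotent orbit is determined by the
conjugacy class of its neutral element. So lemma 3 for $\nu=h/2$ shows
\begin{equation}
\Oo'\subseteq\overline\Oo\ ,\quad\Oo'\neq\Oo\qquad\Longrightarrow\qquad r(\Oo')<r(\Oo)\ .
\end{equation}
In particular, for every real number $c$ the union of the orbits with $r(\Oo)\leq c$ is closed.
Lemma 2, applied to these sets, gives
\begin{equation}
r(\eta)=\min\{\,r(\Oo_S)\ :\ a_S\neq0\,\}\ .
\end{equation}

{\bf Lemma 4}. {\it For every orbit $S$ we have $r(\Oo_S)\leq|\nu_S|$. Equality holds if and only
if $\phi_S=\phi_\psi$ for an Arthur parameter $\psi$. In this case $h_\psi=2\nu_S$, the group
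$\psi(SL(2,\C))$ lies in $H$, and $\Oo_S$ is the nilpotent orbit which it defines.}

Choose $(y,P)\in S$ with $\theta\hat T=\hat T$ and put $\nu=\nu_S$. Then $\theta\nu=\nu$. Let
$\xi\in\fs\cap\fn$ be a point of $\Oo_S$. Since $\xi=-\theta\xi$, it lies in
$\fn\cap\theta\fn$. So it is a sum of root vectors for roots $\alpha$ of $H$ for which both
integers $\alpha(\lambda)$ and $\alpha(\mu)$ are positive. For these roots
$$ \alpha(\nu)=\tfrac12\bigl(\alpha(\lambda)+\alpha(\mu)\bigr)\ \geq\ 1\ , $$
with equality only if $\alpha(\lambda)=\alpha(\mu)=1$. Now lemma 3 gives $r(\Oo_S)\leq|\nu|$.

Suppose that equality holds. Let $(\xi_1,2\nu,f_1)$ be the triple of lemma 3, and let
$\iota:SL(2,\C)\to H$ be the associated homomorphism. We have just seen that
$[\lambda,\xi_1]=[\mu,\xi_1]=\xi_1$. From $\theta\nu=\nu$ we also get $\theta\xi_1=-\xi_1$.
Therefore $\phi_S(z)$ multiplies $\xi_1$ by $z\bar z$, and $\phi_S(j)=\exp(-\pi i\lambda)y$ fixes
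$\xi_1$. All of $\phi_S(W_\R)$ fixes $\nu$. Hence
$$ \psi_0(w)=\phi_S(w)\,\|w\|^{-\nu} $$
is a homomorphism whose image fixes $\xi_1$ and $\nu$. It fixes $f_1$ as well, since the third
member of a triple is determined by the other two. For real $t>0$ we have
$\psi_0(t)=t^{\lambda+\mu-2\nu}$, and this exponent is purely imaginary. As $W_\R$ is the
product of $\R_{>0}$ and a compact group, $\psi_0$ is bounded. Thus
$\psi(w,g)=\psi_0(w)\iota(g)$ is an Arthur parameter with $\phi_\psi=\phi_S$.

Conversely let $\phi_S=\phi_\psi$, and let $(\xi,h_\psi,f)$ be the triple defined by $\psi$. The
boundedness of $\psi(\R_{>0})$ gives $h_\psi=2\nu$. The element $\phi_\psi(z)$ acts on $\xi$ by
$z\bar z$ and on $f$ by its inverse. So $[\lambda,\xi]=\xi$ and $[\lambda,f]=-f$. In particular
the triple lies in $\fh$, and $\xi\in\fn$. Since $\phi_\psi(j)$ fixes $\xi$, we have
$\theta\xi=-\xi$. Hence the orbit $\Oo$ of $\xi$ lies in the closure of $\Oo_S$. By (7) and the
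first part of the proof
$$ |\nu|=r(\Oo)\ \leq\ r(\Oo_S)\ \leq\ |\nu|\ , $$
and by (7) again $\Oo=\Oo_S$. This proves lemma 4.

{\it Conclusion}. For every $S$ with $a_S\neq0$, formulas (4) and (8) and lemma 4 give
$$ r(\eta)\ \leq\ r(\Oo_S)\ \leq\ |\nu_S|\ \leq\ e(\eta)\ . $$
This is the inequality of theorem 1. If $r(\eta)=e(\eta)$, then by lemma 4 each of these $S$
comes from an Arthur parameter with $|h_\psi|=2e(\eta)$. Conversely suppose that each of them
comes from an Arthur parameter with $|h_\psi|=2c$. Then $r(\Oo_S)=|\nu_S|=c$ for all of them, and
(4) and (8) give $r(\eta)=e(\eta)=c$. Only lemma 3 is left.

{\it The lemma on triples}. The nonnegative eigenspaces of $\ad\nu$ and of $\ad h$ define two
parabolic subgroups of $H$. Their intersection contains a maximal torus $T'$ of $H$. So there are
elements $u$ and $u'$ of their respective unipotent radicals such that $\nu'=\Ad(u)\nu$ and
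$h'=\Ad(u')h$ lie in $X_*(T')\otimes\R$. The decreasing filtration of $\fh$ by the eigenvalues of
$\nu'$ is the same as for $\nu$, and likewise for $h'$ and $h$.

The element $\xi'=\Ad(u')\xi$ has $h'$-eigenvalue $2$, and it is congruent to $\xi$ modulo higher
eigenvalues. So it is the component of $\xi$ for the $h'$-eigenvalue $2$. Since $\nu'$ commutes
with $h'$, this component is still a sum of $\nu'$-eigenvectors with eigenvalues $\geq1$. Put
$$ \kappa=\nu'-\tfrac12h'\ . $$
Then $\xi'$ is a sum of $\kappa$-eigenvectors with eigenvalues $\geq0$. We claim that
$(\kappa,h')\geq0$.

Let $V$ be a simple ideal of $\fh$, and let $b_1<\dots<b_m$ be the eigenvalues of $\ad\kappa$ on
$V$. Let $V_i$ be the sum of the eigenspaces with eigenvalues $\geq b_i$. It is stable under
$\ad\xi'$ and $\ad h'$. Now $\xi'$ and $h'$ belong to an $\mathfrak{sl}_2$-triple, so
$(\ad\xi')^k$ is injective on the $h'$-eigenspace for $-k$, for all $k>0$. Hence
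$\tr(\ad h'\,|\,V_i)\geq0$, and this trace vanishes for $V_1=V$. Summation by parts gives
$$ \tr(\ad\kappa\,\ad h'\,|\,V)=\sum_{i=2}^m(b_i-b_{i-1})\,\tr(\ad h'\,|\,V_i)\ \geq\ 0\ . $$
The center and the simple ideals of $\fh$ are mutually orthogonal, and $h'$ lies in
$[\fh,\fh]$. On each simple ideal our form is a positive multiple of the Killing form. This
proves the claim. Therefore
$$ |\nu|^2=\tfrac14|h|^2+(\kappa,h')+|\kappa|^2\ \geq\ \tfrac14|h|^2\ . $$
Equality forces $\kappa=0$, that is $h'=2\nu'$. Then $\xi'$ is the component of $\xi$ for the
$\nu'$-eigenvalue $1$. The element $\Ad(u)^{-1}\xi'$ has $\nu$-eigenvalue $1$ and is congruent to
$\xi$ modulo higher eigenvalues, so it is $\xi_1$. Applying $\Ad(u^{-1}u')$ to $(\xi,h,f)$ we
obtain the required triple. This proves lemma 3, and with it theorem 1.

\underbar{Proof of theorem 2}: Let $\phi=\phi_S$, so that $c=|\nu_S|$. If $\phi=\phi_\psi$, then
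$\eta_\psi$ satisfies (a) by (3), and it satisfies (b) by (8) and lemma 4.

Conversely let $\eta$ satisfy (a) and (b). Then $e(\eta)=c\leq r(\eta)$. By theorem 1, $\eta$ is
a linear combination of characters $\eta_{S'}$, where each $S'$ comes from an Arthur parameter
and $|\nu_{S'}|=c$. By (3) the coefficient of $\eta_{S'}$ is the coefficient in $\eta$ of any
member of $\Pi_{\phi_{S'}}$. According to (a) it is $1$ for $S'=S$ and $0$ otherwise. So $S$
comes from an Arthur parameter $\psi$, and $\eta=\eta_\psi$.

Finally let $\sigma$ be a type of $\eta_S$. Lemma 2 for $Z=\overline{\Oo_\sigma}$ shows
$\Oo_S\subseteq\overline{\Oo_\sigma}$. Lemma 2 for $Z=\overline{\Oo_S}$ provides a type with
$\Oo_\sigma\subseteq\overline{\Oo_S}$, and for this type $\Oo_\sigma=\Oo_S$. By lemma 4 this is
the orbit defined by $\psi$. Theorem 2 follows.

{\it Example}. Let $G(\R)$ be a complex group $G_1(\C)$, with Weyl group $W_1$. Every character
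is then stable. Let $\lambda_1$ and $\lambda_2$ be regular weights of $G_1$. The standard
characters with infinitesimal character $(\lambda_1,\lambda_2)$ are induced from
$z^{\lambda_1}\bar z^{w\lambda_2}$ for $w\in W_1$, and $W_1\times W_1$ acts on them by the regular
representation. So theorem 1 becomes an uncertainty principle on the Weyl group. For every
nonzero function $b$ on $W_1$
$$ \max\{\,|\lambda_1+w\lambda_2|:b(w)\neq0\,\}\ \geq\
   \min\bigl\{\,2r(\Oo_\sigma):{\textstyle\sum_w}\,b(w)\sigma(w)\neq0\,\bigr\}\ . $$
For $G_1=GL(3)$ and $\lambda_1=\lambda_2=(1,0,-1)$ the squares on the left take the values
$0,2,2,6,6,8$. Those on the right are $0,2,8$ for the trivial, the reflection and the sign
representation. The extremal functions for the value $2$ are thus supported on three elements and
have sum zero. They form a plane, in accordance with the two Arthur parameters of Jordan type
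$(2,1)$ with this infinitesimal character.

{\it Remark on the hypotheses}. Stability cannot be omitted from theorem 1. A holomorphic
discrete series representation $\pi$ of $Sp(4,\R)$ has a compact simple root $\alpha$, and
$s_\alpha\Theta_\pi=-\Theta_\pi$. So the trivial representation is not a type, and
$r(\pi)>0=e(\pi)$. The trivial representation of $SU(2)$ shows in the same way that $G$ has to be
quasi-split. For Arthur's problem this is no restriction. The packets of the inner forms, and
their pairings with the component groups, are determined by the stable characters of quasi-split
groups through the endoscopic identities of \cite{A}; see \cite{ABV}, chapter 26.

{\it Remark on computation}. In the situation of theorem 2 let $\varepsilon\in\C[W(\lambda)]$ be
the sum of the central idempotents of all $\sigma$ with $r(\Oo_\sigma)<c$. By (1), conditions (a)
and (b) read
$$ \eta=I_S+\sum_{|\nu_{S'}|<c}x_{S'}I_{S'}\ ,\qquad\varepsilon\,\Theta_\eta=0\ . $$
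This is a finite linear system for the $x_{S'}$. It can be written down from theorem 3, the
character table of $W(\lambda)$ and the Springer correspondence, without characteristic cycles or
Kazhdan--Lusztig polynomials. It is solvable exactly when $\phi_S$ comes from an Arthur
parameter, and its unique solution is the expansion of $\eta_\psi$ in standard characters.

{\it Remark on tensor products}. A weakly unipotent representation in the sense of \cite{V3} is
one whose infinitesimal character cannot be shortened by tensoring with a finite dimensional
representation. Theorem 1 gives a counterpart for exponents, valid for all Arthur parameters.

{\bf Corollary}. {\it Let $V$ be an algebraic representation of $G$, and let $\eta\neq0$ be the
part of $\eta_\psi\otimes V$ with some fixed infinitesimal character. Then
$e(\eta)\geq|h_\psi|/2$. In case of equality $\eta$ is a linear combination of characters
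$\eta_{\psi'}$, and its constituents are unitary.}

Indeed put $\Theta=\Theta_{\eta_\psi}$ and $c=|h_\psi|/2$. The character $\eta$ is stable, since
multiplication by the character of $V$ and projection to an infinitesimal character preserve
stability. It is a sum of values $\Theta(\lambda_1)$, with all $\lambda_1$ in one $W$-orbit. The
family attached to $\Theta(\lambda_1)$ is the average of $\Theta$ over
$W_{\lambda_1}\subseteq W(\lambda)$. So every type of $\Theta(\lambda_1)$ is a type of
$\eta_\psi$, and satisfies $r(\Oo_\sigma)\geq c$. The characters with a given infinitesimal
character, all of whose types satisfy this bound, form a vector space. Hence $r(\eta)\geq c$, and
the corollary follows from theorem 1 and \cite{AIMV}.

\end{document}
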